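# Merging of Pair Formation and Phase Coherence in a Three-Dimensional Electron Gas with δ-Function Attraction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a three-dimensional electron gas with a δ-function attraction and a smooth Debye cutoff, keeping the interaction between pairs of every total momentum. We prove that it is superconductive at sufficiently large but finite Fermi energy. For every fixed coupling strength, the exact transition temperature $T_c$ tends to the mean-field temperature of pair formation $T^*$ as $\epsilon_F/\omega_D\to\infty$. Below the transition, the exact long-range order parameter tends to the BCS gap. Above it, the pair susceptibility is finite. The merging of $T_c$ with $T^*$, which Babaev and Kleinert inferred from an approximate XY model, is thus derived from the fermion Hamiltonian.

## 1. Introduction

In the crossover from BCS superconductivity to Bose condensation of pairs [1–3], two temperatures have to be distinguished. At $T^*$ the pair field acquires a modulus, and at $T_c$ its phase becomes ordered. A pseudogap state lies between them.

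Babaev and Kleinert [4] followed both temperatures through the crossover for a δ-function attraction. They took the modulus from the gap equation and described the phase by an XY model obtained from a gradient expansion. In three dimensions they estimated the transition of this model by lattice mean-field theory, and found that $T_c$ merges with $T^*$ when $T^*/\epsilon_F$ is small. This reasoning assumes that the fermions may be replaced by a phase field of frozen modulus. It does not establish that the Hamiltonian has an ordered phase.

The closest exact results are the following.

1. Mean-field theory is exact for the reduced BCS Hamiltonian, whose interaction has infinite spatial range. See [5] for a recent proof and [6] for a retarded version.
2. For the δ-function interaction, Lehmann [7] proved that the BCS configuration minimizes the real part of the effective potential. Feldman, Magnen, Rivasseau and Trubowitz [8] observed that the Fermi surface supplies a large parameter $N$. Magnen and Unterberger [9] developed this into a constructive expansion for two dimensions and $T=0$.
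3. For the half-filled attractive Hubbard model at strong coupling, pair order was recently proved in the ground state, and at low temperature in dimensions four and higher [10].
4. For spins and bosons, continuous symmetry breaking has been proved with reflection positivity [11] and without it [12–14].

We know of no earlier proof of superconductivity at $T>0$ for the three-dimensional electron gas with a local attraction. We give one here, and determine $T_c$ asymptotically.

The main new step replaces the gradient expansion. A pair source is applied in a finite region and its phase is twisted. By a Lee–Yang theorem, the response is that of an electrical network with nonnegative conductances. Rigidity of the modulus lets us compare the networks produced by different sources. We then show that in three dimensions the conductance grows with the length scale. The fermionic Lee–Yang theorem is due to Rayudu, Misawa, Zhao and Takahashi [15] (see also [16]). We include a proof of the form needed here.

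The paper is organized as follows. Section 2 defines the model and states the result. Section 3 treats the modulus of the pair field, Section 4 the normal state, and Section 5 the phase fluctuations. The appendices contain the free-energy bounds and the Lee–Yang argument.

## 2. Model, Gap Equation, and Transition Temperature

The electrons move in a periodic box of volume $V=L^3$, with $\xi_k=k^2/2m-\epsilon_F$. We choose units with $\hbar=k_B=\omega_D=v_F=1$ and take $L$ to be an integer. The density of states per spin at the Fermi level is then
$$N=k_F^2/2\pi^2=2\epsilon_F^2/\pi^2 .$$

The Debye cutoff is a smooth even function $w(\xi)$, nonincreasing in $|\xi|$, with $w(0)=1$ and $w=0$ for $|\xi|\ge1$. Put
$$\psi_\sigma(x)=V^{-1/2}\sum_k w(\xi_k)e^{ikx}c_{k\sigma},\qquad \rho_\sigma=\tfrac12[\psi^\dagger_\sigma,\psi_\sigma]=\psi_\sigma^\dagger\psi_\sigma-\nu,\qquad P=\psi_\downarrow\psi_\uparrow .$$
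The Hamiltonian is
$$H=H_g=K-g\int\rho_\uparrow\rho_\downarrow\,d^3x,\qquad K=\sum_{k\sigma}\xi_kc^\dagger_{k\sigma}c_{k\sigma},\qquad g=\lambda/N>0. \tag{1}$$
The constant $\nu=O(N)$ subtracts the leading Hartree shift.

The gap equation reads
$$1=\lambda\int d\xi\,\frac{w^4}{2E}\tanh\frac{E}{2T},\qquad E^2=\xi^2+w^4\Delta_T^2. \tag{2}$$
It has a unique solution $\Delta_T>0$ for $T<T^*$, where $T^*$ solves (2) with $\Delta_T=0$.

Let $\mathcal P=\int P\,d^3x$. In the Gibbs state of (1), with no external source, define
$$\sigma(T)=\limsup_{L\to\infty}\frac{g^2}{V^2}\langle\mathcal P^\dagger\mathcal P\rangle,\qquad T_c=\sup\{T:\sigma(T)>0\}.$$
For $T<T^*$ we divide the box into unit cells centered at integer points $x$ and put
$$\Psi_x=\frac g{\Delta_T}\int_{\text{cell }x}P .$$

**Theorem.** *Fix $\lambda>0$ and $w$.*

*(a) Let $\mathcal T\subset(0,T^*)$ be compact and $\delta>0$. There is $N_0$ such that, for $N\ge N_0$, $T\in\mathcal T$ and all sufficiently large $L$,*
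$$|\langle\Psi_x^\dagger\Psi_y\rangle-1|\le\delta\quad\text{for all }x,y .$$

*(b) Let $T_1>T^*$. There is $N_0$ such that, for $N\ge N_0$ and $T\ge T_1$, the uniform pair susceptibility stays bounded as $L\to\infty$, and $\sigma(T)=0$.*

*Consequently, as $\epsilon_F/\omega_D\to\infty$,*
$$T_c\to T^*,\qquad \sigma(T)\to\Delta_T^2\quad(0<T<T^*). \tag{3}$$

The thermodynamic limit is taken first, at finite $\epsilon_F$. Below, $o(\cdot)$ refers to $N\to\infty$ with $L$ sufficiently large depending on $N$. Constants $C,c>0$ do not depend on $N$ or $L$, and are uniform on the compact temperature set under consideration.

We shall use three general facts.

**Locality.** Modes with $|\xi|>1$ do not interact. We may therefore replace $K$ by $\sum\tilde\xi_k(c^\dagger c-\frac12)$, where $\tilde\xi=\xi\, w_1(\xi)^2$ and $w_1$ is smooth, even, equal to one on $[-1,1]$ and zero outside $[-2,2]$. We use the normalized trace $\operatorname{tr}$ and write
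$$f(H)=-\frac TV\log\operatorname{tr}e^{-\beta H}.$$

For a smooth function $\zeta$ supported in $[-2,2]$, let $\zeta_x$ be the wave packet centered at $x$ with Fourier coefficients $\zeta(\xi_k)$. The $k$-derivatives of $\zeta(\xi_k)$ are bounded uniformly in $N$, and its support has volume $O(N)$. Plancherel's theorem gives
$$\|1_{|y-x|\ge r}\,\zeta_x\|\le C\sqrt N(1+r)^{-5}. \tag{4}$$
Thus $H/N$ is an integral of polynomials in bounded, rapidly decaying fields, and $\|\Psi_x\|\le C$.

Let $Y,Y'$ be integrals of bilinears in $\psi,\psi^\dagger$, each over a subset of a cell. By (4), commuting $Y$ with $c(\zeta_x)$ or its adjoint gives a field of norm at most $C\sqrt N(1+\text{distance})^{-5}$. Hence
$$\|[Y,Y']\|+\|[Y,[H,Y']]\|\le CN. \tag{5}$$
The same holds for the locally perturbed Hamiltonians used below.

**Duhamel products.** For Hermitian $Y$, the Duhamel product $(Y,Y)=\int_0^1\langle e^{a\beta H}Ye^{-a\beta H}Y\rangle\,da$ obeys [17]
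$$0\le\langle Y^2\rangle-(Y,Y)\le\tfrac\beta{12}\langle[Y,[H,Y]]\rangle. \tag{6}$$

**Lemma 1 (Lee–Yang property).** *For every $g\ge0$:*

*(i) $\operatorname{tr}\exp[-\beta H+\int(uP^\dagger+vP)]\ne0$ if $u,v$ are constant on cells, have positive real parts on some set of cells, and vanish elsewhere.*

*(ii) For $\operatorname{Re}h>0$ and $\operatorname{Re}u>0$, with all fields in the bracket at one point,*
$$\operatorname{tr}\big[1+u(P+P^\dagger)+u^2\rho_\uparrow\rho_\downarrow\big]e^{-\beta(H-h(\mathcal P+\mathcal P^\dagger))}\ne0 .$$

The proof is in Appendix B.

## 3. Modulus of the Pair Field

Deviations from a locally constant field of unit modulus are measured by
$$d_x=(\Psi_x^\dagger\Psi_x-1)^2+\sum_{i=1}^3(\Psi_x-\Psi_{x+e_i})^\dagger(\Psi_x-\Psi_{x+e_i}).$$
Appendix A proves the following bounds.

**Lemma 2.** *(i) For $T\in\mathcal T$ there is $\kappa_1>0$ with*
$$f\Big(H-\kappa_1N\sum_xd_x\Big)\ge f(H)-o(N).$$
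*(ii) On a compact set of temperatures above $T^*$ there is a constant $\chi>0$ such that, uniformly for $0\le g'\le g$ and $0\le h\le1$,*
$$f(H_{g'})\le f(K),\qquad f\big(H_{g'}-h(\mathcal P+\mathcal P^\dagger)\big)\ge f(K)-\chi Nh^2-o(N).$$

For the rest of this section $T\in\mathcal T$. Given complex sources $s_x$, add
$$\tfrac12\sum_x(s_x\Psi_x^\dagger+\bar s_x\Psi_x)$$
to $-\beta H$. Call the resulting state $\langle\cdot\rangle_s$, and let $F(s)$ be the logarithm of the partition function, normalized by $F(0)=0$. The function $F$ is convex and nonnegative, and is invariant under $s\to e^{i\alpha}s$.

Write $\Psi_x=\Psi_x^1+i\Psi_x^2$ with Hermitian parts, and put $a_x(s)=(\Psi^1_x,\Psi^1_x)_s+(\Psi^2_x,\Psi^2_x)_s$. By (5) and (6),
$$|a_x(s)-1|\le\langle d_x\rangle_s^{1/2}+O(1/N). \tag{7}$$

**Lemma 3.** *Fix $s_0$. Let $\Omega$ be a cube of cells, or a union of two equal cubes, of any size. Uniformly in $\Omega$ and in sources supported in $\Omega$ with $|s_x|\le s_0$,*
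$$\sum_{x\in\Omega}\langle d_x\rangle_s=o(1)\,|\Omega| .$$

*Proof.* Fix a cube $B$ of side $R$. Decouple it from its complement by restricting each wave packet to the side on which its term is centered. By (4), this changes $H$ and $H-\kappa_1N\sum_Bd_x$ by $O(NR^2)$ in norm. Decoupling the source and removing it from $B$ costs $O(s_0R^3)$.

The trace now factorizes. Let $\Phi$ be the increase in the logarithm of the partition function of the isolated cube when $-\kappa_1N\sum_Bd_x$ is added. Convexity gives
$$\beta\kappa_1N\sum_B\langle d_x\rangle_s\le\Phi+CNR^2+Cs_0R^3 .$$
Next tile the box with copies of $B$ and decouple them all. The leftover volume is negligible as $L\to\infty$, so Lemma 2(i) gives $\Phi\le CNR^2+o(N)R^3$. Therefore
$$R^{-3}\sum_B\langle d_x\rangle_s\le C/R+o(1).$$
Covering $\Omega$ with such cubes proves the claim when its side tends to infinity. At $s=0$, translation invariance gives $\langle d_x\rangle_0\to0$.

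It remains to treat bounded $\Omega$. If $\sum|s_x|$ is bounded, so is the relative entropy of $\langle\cdot\rangle_s$ with respect to $\langle\cdot\rangle_0$. The entropy inequality then gives $b\langle A\rangle_s\le C+\log\langle e^{bA}\rangle_0$ for all $b>0$. For uniformly bounded $A\ge0$ it follows that
$$\langle A\rangle_0\to0\quad\Longrightarrow\quad\langle A\rangle_s\to0. \tag{8}$$
Apply this to $A=d_x$. ∎

Put $\|A\|_0=\langle A^\dagger A\rangle_0^{1/2}$. The next lemma says that locally aligned pair fields behave as classical rotors. Here $I_n$ denotes the modified Bessel function.

**Lemma 4.** *Let $N\to\infty$. Let $X,X'$ be convex combinations of the $\Psi_x$, each within $o(1)$ of some single $\Psi_y$ in the norm $\|\cdot\|_0$. Let $\mathcal Z(s,s')$ be the normalized partition function with sources $s$ on $X$ and $s'$ on $X'$. Along a subsequence, with all derivatives,*
$$\mathcal Z(s,s')\to\int\mu(d\vartheta)\,I_0(|s+s'e^{i\vartheta}|), \tag{9}$$
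*where $\mu$ is a probability measure on the circle. Moreover $\|X-X'\|_0^2\to\int|1-e^{i\vartheta}|^2d\mu$.*

*Proof.* As entire functions of the four real source components, the $\mathcal Z$ are locally uniformly bounded. Take a convergent subsequence.

By Lemma 3 and (5), $\langle(X^\dagger X-1)^2\rangle_0\to0$, and likewise for $X'$. By (8) and (6), the limit satisfies $\nabla_s^2\mathcal Z=\nabla_{s'}^2\mathcal Z=\mathcal Z$. Gauge invariance then gives
$$\mathcal Z=\sum_n\mu_nI_n(|s|)I_n(|s'|)e^{in(\arg s-\arg s')},\qquad\mu_0=1 .$$
The nonnegative functions $\alpha\mapsto\mathcal Z(\tau e^{i\alpha},\tau)/I_0(\tau)^2$ have Fourier coefficients tending to $\mu_n$ as $\tau\to\infty$. So the $\mu_n$ are the coefficients of a probability measure, and the addition theorem for $I_0$ gives (9). The last assertion follows from the second derivatives at zero. ∎

## 4. Normal State above $T^*$

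Lemma 2(ii) alone would still allow an order parameter that is nonzero but small. To exclude it, we show that the Lee–Yang zeros stay away from the origin while the coupling is switched on. The argument is in the spirit of the barrier method [18].

Put $p(g',h)=-f(H_{g'}-h(\mathcal P+\mathcal P^\dagger))$. By Lemma 1(i) and Hadamard's factorization,
$$p(g',h)=p(g',0)+\frac TV\sum_j\log(1+h^2/y_j^2),\qquad0<y_1\le y_2\le\dots$$
At $h=iy$, with $0\le y<y_1$, define
$$b=-\tfrac12\partial_yp=\frac TV\sum_j\frac y{y_j^2-y^2},\qquad D=\partial_{g'}p=\langle\rho_\uparrow\rho_\downarrow\rangle .$$
Let $D_0$ be the value of $D$ at $y=0$.

Factor the polynomial of Lemma 1(ii) as
$$1+u\,\partial_hp+u^2D=(1+ur_+)(1+ur_-).$$
Then $\operatorname{Re}r_\pm\ge0$ for $\operatorname{Re}h\ge0$, away from the zeros. At $h=iy$ the sum $r_++r_-=2ib$ is imaginary. Hence $r_\pm=ie_\pm$ with real
$$e_\pm=b\pm\sqrt{b^2+D}.$$

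Where these two values are distinct, the Cauchy–Riemann equations give $\partial_ye_\pm\ge0$. They coincide either at isolated points or identically, and in the latter case both equal $b$. So both are nondecreasing. In particular $e_-\ge-\sqrt{D_0}$, and $e_+\le2b+\sqrt{D_0}$. Since $D=-e_+e_-$,
$$\partial_{g'}b=\tfrac12\partial_y(e_+e_-)\le e_+\partial_yb\le\big(2b+\sqrt{D_0}\big)\partial_yb. \tag{10}$$

Start at a point where $b\le b_0$, and follow the curve
$$dy/dg'=-3b_0-\sqrt{D_0}. \tag{11}$$
By (10), $b\le b_0$ along this curve as long as $y>0$. The curve cannot meet $y_1(g')$, because $b$ diverges there.

**High temperature.** At $g'=0$ the zeros satisfy $y_j^2=(\omega_n^2+\xi_k^2)/w^4\ge\pi^2T^2$, with $\omega_n$ the fermionic Matsubara frequencies. At $y=\pi T/2$ this gives $b\le CN$, with $C$ independent of $T$. Also $D_0\le\nu^2$. Thus $y$ falls by at most a constant between $g'=0$ and $g'=g$. It stays positive if $T\ge T_2$, for a suitable $T_2$.

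**The range $T_1\le T\le T_2$.** Suppose $y_1(g_0)\ge2y_0$, where $y_0\in(0,1]$ is independent of $N$ and $L$. Use Lemma 2(ii) at $h=y_0$, and the inequality $x/(1-x)\le\frac32\log(1+x)$ for $0\le x\le\frac14$. For large $N$ we obtain
$$b(g_0,y_0)\le b_0:=2\chi Ny_0 .$$

Follow (11) over a coupling interval of length at most $1/(24\chi N)$. The first term lowers $y$ by at most $y_0/4$. Lemma 2(ii) gives $\int D_0\,dg'=o(N)$, so $\int\sqrt{D_0}\,dg'=o(1)$ by Schwarz's inequality. Hence $y_1>y_0/2$ at the end of the interval, and the step can be repeated with $y_0/4$.

Starting from $g_0=0$, we reach $g$ in $\lceil24\chi\lambda\rceil$ steps, a number independent of $N$.

In both temperature ranges, the susceptibility $\partial_h^2p(g,0)\le2b/y$ is bounded uniformly in $L$. Equations (4) and (6) then give $\langle\mathcal P^\dagger\mathcal P\rangle=O(V)$. This proves part (b).

## 5. Phase Fluctuations and the Superconductive Transition

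We now take $T\in\mathcal T$.

### 5.1 Response to a twist of the source

Continue $F$ analytically by replacing $(s,\bar s)$ with independent variables $(u,v)$. Put $Z=e^F$, $m_x=2\partial_{v_x}F$ and $\tilde m_x=2\partial_{u_x}F$. Then $a_x=4Z^{-1}\partial_{u_x}\partial_{v_x}Z$, and we define
$$\gamma_x=a_x-m_x\tilde m_x=2\partial_{u_x}m_x .$$
For physical sources, $m_x=\langle\Psi_x\rangle_s$ and $\gamma_x=a_x-|m_x|^2\ge0$.

In a basis of real one-particle functions, $H$ and $\Psi_x$ are real matrices. Thus $Z(u,v)=Z(v,u)$, and $Z$ is real for real arguments. Gauge invariance gives $Z(cu,v/c)=Z(u,v)$ for $c\ne0$.

Consider the domain of Lemma 1(i), and a cell $x$ carrying a source. The gauge identity with $c=|v_x|^{1/2}$ shows that $Z$ has order at most $\frac12$ in $v_x$. It is therefore a product over its zeros, all of which have $\operatorname{Re}v_x\le0$. This gives $\operatorname{Re}m_x\ge0$, with strict inequality by the open mapping theorem. Applying the same argument to $\partial_{v_x}Z$ as a function of $u_x$, we find
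$$\operatorname{Re}m_x>0,\qquad\operatorname{Re}\tilde m_x>0,\qquad\operatorname{Re}(a_x/m_x)\ge0. \tag{12}$$

Rotating all sources by a common phase in (12) yields, for $0\le\alpha<\pi/2$,
$$\arg u_y,\,-\arg v_y\in[0,\alpha]\ \text{ for all }y\quad\Longrightarrow\quad\arg m_x\in[0,\alpha]. \tag{13}$$
Rotating only $u_x$ shows that $\gamma_x\ge0$ at all real positive $(u,v)$.

For a real source $s\ge0$, put $|s|=\sum s_x$ and
$$Q_s(\phi)=-\partial_\alpha^2F(se^{i\alpha\phi})\big|_{\alpha=0}.$$
We have $\partial_{\phi_x}F(se^{i\phi})=s_x\operatorname{Im}(e^{-i\phi_x}m_x)$. By (13) and gauge invariance, the derivatives $\partial_{\phi_y}\arg m_x$ at $\phi=0$ are nonnegative and sum to one. Consequently
$$Q_s(\phi)=\tfrac12\sum_{x,y}J_s(x,y)(\phi_x-\phi_y)^2,\qquad J_s\ge0,\qquad\sum_yJ_s(x,y)\le Cs_x. \tag{14}$$
The symmetric conductances $J_s$ take the place of the XY stiffness.

Let $|\phi_x|\le1$. The sources $(se^{i\alpha\phi},se^{-i\alpha\phi})$ lie in the Lee–Yang domain for complex $|\alpha|<\pi/2$. By (12) and Carathéodory's bound for functions with nonnegative real part,
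$$|m_x|+|\tilde m_x|+|a_x|\le C\qquad(|\alpha|\le1). \tag{15}$$
Both $F$ and $\gamma_x$ are even in $\alpha$. For small real $\alpha$, Cauchy's estimates give
$$F(se^{i\alpha\phi})=F(s)-\tfrac12\alpha^2Q_s(\phi)+O(\alpha^4|s|), \tag{16}$$
and $\gamma_x(\alpha)+\gamma_x(i\alpha)=2\gamma_x(0)+O(\alpha^4)$. An imaginary twist corresponds to real positive $(u,v)$, so $\gamma_x(i\alpha)\ge0$. Therefore
$$\gamma_x(\alpha)\le2\gamma_x(0)+C\alpha^4. \tag{17}$$

### 5.2 Comparison of different sources

Call a set of cells $\Omega$ and a source strength $t>0$ *$\eta$-rigid* if, for sources supported in $\Omega$,
$$\sum_{x\in\Omega}|a_x(s)-1|\le\eta|\Omega|\qquad\text{whenever }|s_x|\le2t, \tag{18}$$
$$F(s)\ge|s|-\eta t|\Omega|\qquad\text{whenever }0\le s_x\le2t. \tag{19}$$
A source is *admissible* if $0\le s\le t1_\Omega$.

**Lemma 5.** *Let $(\Omega,t)$ be $\eta$-rigid, with $\eta$ small. For each admissible $s$ and each $\phi:\Omega\to[0,1]$ there is $\theta:\Omega\to[0,1]$ such that, for every admissible $s'$,*
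$$Q_{s'}(\theta)+\sum_xs_x(\theta_x-\phi_x)^2\le Q_s(\phi)+C\eta^{1/3}t|\Omega|. \tag{20}$$

*Proof.* Put $S=t|\Omega|$, $r=\alpha^2=\eta^{1/3}$, and $\hat s=s+rt1_\Omega$. Differentiating $F$ in the added source and using (15) and Cauchy's estimate gives
$$|Q_{\hat s}(\phi)-Q_s(\phi)|\le CrS .$$

By convexity and (19), $\sum\hat s_xm_x(\hat s)\ge F(\hat s)\ge|\hat s|-\eta S$. Since $m_x^2\le a_x$, condition (18) gives $\sum(m_x-1)_+\le\eta|\Omega|$. Together these imply $\sum(1-m_x)_+\le3\eta|\Omega|/r$, and hence $\sum\gamma_x(\hat s)\le C\eta^{2/3}|\Omega|$.

From now on let $m_x$ refer to the twisted source $\hat se^{i\alpha\phi}$. By (17) and (18),
$$\sum_\Omega\big|\,|m_x|-1\big|\le C\eta^{2/3}|\Omega| .$$
Define $\theta_x=\alpha^{-1}\arg m_x$, which lies in $[0,1]$ by (13). Convexity of $F$ gives
$$F(s'e^{i\alpha\theta})\ge F(\hat se^{i\alpha\phi})+\sum s'_x|m_x|-\sum\hat s_x|m_x|\cos\alpha(\theta_x-\phi_x).$$

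Replace $|m_x|$ by one, expand the cosine, and apply (16) on both sides. Use (19) for $F(\hat s)$, and $F(s')\le\sum s'_xa_x(s')^{1/2}\le|s'|+\eta S$. The result is
$$\tfrac12\alpha^2\Big[Q_{s'}(\theta)+\sum\hat s_x(\theta_x-\phi_x)^2-Q_{\hat s}(\phi)\Big]\le C\eta^{2/3}S,$$
which proves (20). ∎

By (14), $Q_{s'}(\phi)\le2Q_{s'}(\theta)+C\sum s'_x(\theta_x-\phi_x)^2$. Hence
$$Q_{s'}(\phi)\le CQ_s(\phi)+C\eta^{1/3}t|\Omega|\qquad(0\le s'\le s). \tag{21}$$

### 5.3 Change of scale

Let $\Lambda_R=\{x:|x|_\infty\le R\}$, and define
$$\mathcal J(s)=\sum_{i=1}^3Q_s(x_i)=\tfrac12\sum_{x,y}J_s(x,y)|x-y|^2 .$$
Fix a lattice vector $z$. We say that the scale $(R,t)$ is

- *stiff* if $\mathcal J(t1_{\Lambda_R})\ge c_0tR^5$;
- *weakly linked* if $\Lambda_{2R}$ and $z+\Lambda_{2R}$ are disjoint and the source $s$ equal to $t$ on their union satisfies $Q_s(1_{\Lambda_{2R}})\le\kappa tR^3$.

The next scale is $R'=MR$, $t'=8t/M^3$, so that $t'R'^3=8tR^3$.

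**Lemma 6.** *There are constants $c_0\in(0,1]$, $M\in8\mathbb N$ and $\kappa,\eta>0$ with the following property. Suppose that $\Lambda_{R'}$ and $\Lambda_{8R'}\cup(z+\Lambda_{8R'})$ fit in the box and are $\eta$-rigid at strength $t$, and that $(R,t)$ is stiff. Then:*

*(i) $(R',t')$ is stiff;*

*(ii) if $(R,t)$ is weakly linked, so is $(R',t')$.*

*Proof.* The constants are chosen in the order listed.

(i) Suppose $(R',t')$ is not stiff. Apply Lemma 5 on $\Lambda_{R'}$ with source $t'$ and $\phi=(x_i+R')/2R'$, for each $i$. For small $\eta$, rescaling gives a map $\Theta:\Lambda_{R'}\to\mathbb R^3$ with
$$\sum_iQ_{s'}(\Theta_i)+t'\sum_x|\Theta(x)-x|^2\le2c_0t'R'^5 \tag{22}$$
for every admissible $s'$.

Convolve $\Theta$ with an even probability weight on $\Lambda_{R'/2}$ whose lattice gradient has $\ell^2$ norm at most $CR'^{-5/2}$. By (22) and Schwarz's inequality, the result satisfies $|\nabla(\bar\Theta-x)|\le C\sqrt{c_0}$ on $\Lambda_{R'/2}$. We fix $c_0$ so small that
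$$|\bar\Theta(x)-\bar\Theta(y)|\ge\tfrac12|x-y|\quad\text{on }\Lambda_{R'/2}.$$

Put $s^*=t1_{\Lambda_{R'/2}}$. Translating $\Theta$ is equivalent to translating $s^*$, and the translates involved are admissible. Convexity of $Q_{s^*}$, (14) and (22) give
$$\mathcal J(s^*)\le4\sum_iQ_{s^*}(\bar\Theta_i)\le64c_0M^2tR^5. \tag{23}$$

Now place at least $cM^3$ disjoint cubes $b+\Lambda_{2R}$ in $\Lambda_{R'/2}$. For each of them and each $i$, choose a $[0,1]$-valued function $\phi_{b,i}$ supported in the cube, with Lipschitz constant $C/R$, and equal to $(x_i-b_i+R)/2R$ on $b+\Lambda_R$. A pair $x,y$ meets at most two cubes, so
$$\sum_{b,i}Q_{s^*}(\phi_{b,i})\le C\mathcal J(s^*)/R^2 .$$

Choose the cube with the smallest contribution, and apply (21) with $s'=t1_{b+\Lambda_R}$. With (23) we obtain
$$\mathcal J(t1_{\Lambda_R})\le CM^{-3}\mathcal J(s^*)+C_M\eta^{1/3}tR^5\le\big(Cc_0/M+C_M\eta^{1/3}\big)tR^5. \tag{24}$$
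For large $M$ and then small $\eta$, this contradicts the stiffness of $(R,t)$.

(ii) Apply Lemma 5 on the union of the two large cubes, with $\phi=1_{\Lambda_{2R}}$. For small $\eta$ we obtain $\theta$ such that, for every admissible $s'$,
$$Q_{s'}(\theta)+t\sum_{\Lambda_{2R}}(1-\theta)^2+t\sum_{z+\Lambda_{2R}}\theta^2\le2\kappa tR^3. \tag{25}$$

By stiffness and (14), the pairs with $cR\le|x-y|_\infty\le2R$ carry total conductance at least $ctR^3$ in the network of $t1_{\Lambda_R}$. This network has cubic symmetry. Sum (25) over its translates by vectors in $\Lambda_{7R'}$, and average over those pairs and over the cubic group. We find a vector $\ell$, with $cR\le|\ell|_\infty\le2R$, such that
$$\sum_{x\in\Lambda_{6R'}}(\theta_{x+\ell'}-\theta_x)^2\le C_M\kappa R^3$$
for every image $\ell'$ of $\ell$ under the cubic group.

Put $n=2|\ell|_\infty\le4R$. Each vector $\pm ne_i$ is a sum of two such images, so it obeys the same kind of bound on $\Lambda_{4R'}$. Every point of $\Lambda_{4R'}$ can be moved into $\Lambda_{2R}$ by at most $C_M$ inward steps $\pm ne_i$. At most $C_M$ of these paths pass through a given point. Hence
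$$\sum_{\Lambda_{4R'}}(1-\theta)^2\le C_M\kappa R^3 .$$
In the same way, $\sum_{z+\Lambda_{4R'}}\theta^2\le C_M\kappa R^3$.

Let $\bar\theta$ be the average of $\theta$ over translations in $\Lambda_{2R'}$. For small $\kappa$, we have $\bar\theta\ge\frac34$ on $\Lambda_{2R'}$ and $\bar\theta\le\frac14$ on $z+\Lambda_{2R'}$. These cubes are therefore disjoint. For the source $s'$ equal to $t'$ on their union, (14), convexity and (25) give
$$Q_{s'}(1_{\Lambda_{2R'}})\le4Q_{s'}(\bar\theta)\le8\kappa tR^3=\kappa t'R'^3 .\qquad∎$$

The dimension enters in (24), where $M^3$ cubes compete with the factor $M^2$ in (23).

### 5.4 Long-range order

Put $\delta(z)=\|\Psi_z-\Psi_0\|_0$. This function is subadditive, and $\delta(e_i)\to0$ by Lemma 3.

Fix a small $\varepsilon>0$. Suppose that, along a sequence with $N\to\infty$, there is a vector $z$ with $|z|_\infty\le L/7M$ and $\delta(z)\ge\varepsilon$. Choose one with $|z|_\infty$ minimal. Then
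$$|z|\to\infty,\qquad\delta(z)\to\varepsilon,\qquad\delta\le6M\varepsilon\ \text{ on }\Lambda_{3M|z|_\infty}. \tag{26}$$

Consider the scales $R_j=M^j$, $t_j=(8/M^3)^jt_0$. As long as $4R_j<|z|_\infty$, the sets in Lemma 6 lie in $\Lambda_{3M|z|_\infty}$. We first check that they are $\eta$-rigid.

For each fixed $t_0$, condition (18) holds for large $N$, uniformly in $j$, by Lemma 3 and (7).

For (19), choose $\tau_*$ with $\log I_0(\tau_*)>(1-\eta/2)\tau_*$. By Lemma 4, there is $\varepsilon_0>0$ with the following property for large $N$: a source $\tau_*$ on any convex combination $X$ with $\|X-\Psi_0\|_0\le\varepsilon_0$ gives $F\ge(1-\eta/2)\tau_*$. Otherwise a sequence of counterexamples would contradict (9) at $s'=0$.

Take $6M\varepsilon\le\varepsilon_0$ and $t_0\ge\max(1,\tau_*/\eta)$. If $|s|\le\eta t_j|\Omega|$, then (19) follows from $F\ge0$. Otherwise $|s|\ge\tau_*$, and convexity along the ray through $s$ gives $F(s)\ge(1-\eta/2)|s|$. This again implies (19). The restriction on $\varepsilon$ does not depend on $t_0$.

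The first scale is stiff. Indeed, by (8), $\langle\Psi_x-\Psi_y\rangle_s\to0$ for $x,y\in\Lambda_1$ and bounded sources on $\Lambda_1$. Hence $F(s)\to\log I_0(|\sum s_x|)$, and
$$\mathcal J(t_01_{\Lambda_1})\to54\,t_0\,\frac{I_1(27t_0)}{I_0(27t_0)}>c_0t_0 .$$

If the first scale were weakly linked, Lemma 6 would make every later scale weakly linked. This is impossible, since the two cubes eventually overlap. So the first scale is not weakly linked.

Apply Lemma 4 to the averages $X,X'$ of $\Psi$ over $\Lambda_2$ and $z+\Lambda_2$. Each cube has 125 cells. With $\tau=125t_0$, we have shown that the limiting function
$$k_\tau(\alpha)=\frac1\tau\log\int\mu(d\vartheta)\,I_0\Big(2\tau\cos\frac{\alpha-\vartheta}2\Big)$$
satisfies
$$k_\tau''(0)\le-\kappa/125\quad\text{for all large }\tau. \tag{27}$$

By Lemma 1(i), gauge invariance and Hurwitz's theorem, $k_\tau$ is analytic in $|\operatorname{Re}\alpha|<\pi$. Its real part is locally bounded above, uniformly in $\tau$, and $0\le k_\tau(0)\le2$. A subsequence therefore converges to an analytic function $k$ as $\tau\to\infty$. On the real axis,
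$$k(\alpha)=2\cos\big(\tfrac12\operatorname{dist}(\alpha,\operatorname{supp}\mu)\big).$$

This expression has a corner at the midpoint of every gap in the support. The only possible gap is thus centered at $\pi$, and the support is an arc $[-a,a]$. If $a>0$, then $k''(0)=0$, contrary to (27). So $\mu$ is concentrated at zero, and $\|X-X'\|_0\to0$. This contradicts $\delta(z)\to\varepsilon$.

We conclude that, for large $N$, $\delta(z)<\varepsilon$ whenever $|z|_\infty\le L/7M$. Subadditivity gives $\delta\le4M\varepsilon$ throughout the box. Since $\varepsilon$ can be taken arbitrarily small and $\langle\Psi_x^\dagger\Psi_x\rangle\to1$, part (a) follows. ∎

## 6. Conclusion

The electron gas (1) has off-diagonal long-range order at finite temperature and finite Fermi energy. At every fixed $\lambda$, its transition temperature and order parameter approach those of the gap equation as $\epsilon_F/\omega_D\to\infty$. No temperature interval of fixed width remains in which pairs have formed without phase coherence.

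The proof gives no rate of convergence, so it does not test the power law for $T^*-T_c$ proposed in [4]. It also does not treat the Bose side of the crossover or the two-dimensional Kosterlitz–Thouless transition. In two dimensions the gain $1/M$ in (24) is absent.

The Debye cutoff matters for the value of the limit. If the interaction is instead renormalized by a scattering length, as in [4], particle–hole screening is expected to lower $T_c/T^*$ to $(4e)^{-1/3}$ at weak coupling [19].

## Appendix A. Free Energy of the Pair Field

We prove Lemma 2. Let $H'$ be the Hamiltonian whose free energy is to be bounded below. In case (i) put $g'=g$ and $h=0$. In case (ii) put $\Delta_T=0$ and $\kappa_1=0$. Define
$$G(y)=T\log\cosh\frac{\sqrt y}{2T},\qquad E_k^2=\tilde\xi_k^2+w_k^4\Delta_T^2,\qquad w_k=w(\xi_k).$$
The quadratic trial state with constant gap $\Delta_T$, evaluated by Wick's theorem, gives
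$$f(H_{g'})\le f_{\rm BCS}:=\frac{\Delta_T^2}g-\frac2V\sum_kG(E_k^2). \tag{A1}$$
In case (ii), $f_{\rm BCS}=f(K)$.

**Averaged bilinears.** We use the small-source device of the approximating Hamiltonian method [20]. Put $S=\psi^\dagger_\downarrow\psi_\uparrow$, and divide the cells into cubes of side $\epsilon$. Let $Y$ run over the integrals, on these cubes, of the Hermitian components of $\rho_\sigma$, $P$ and $S$.

Add $-\sum t_YY$ to $H'$, with $|t_Y|\le\epsilon$. This changes $f$ by at most $C\epsilon N$. The derivative $\partial\langle Y\rangle/\partial t_Y$ is $\beta$ times the Duhamel variance. Averaging over the $t_Y$ and using (5) and (6), we find a choice for which
$$\sum_Y\operatorname{Var}Y\le C_\epsilon NV. \tag{A2}$$
We work in the corresponding Gibbs state.

**Factorization of the interaction.** Let $W=W(x-y)=\{\psi_\sigma(x),\psi^\dagger_\sigma(y)\}$ and $O=\psi_\uparrow\rho_\downarrow$. Put
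$$A=\tfrac12[\psi^\dagger_\uparrow(x),\psi_\uparrow(y)],\quad B=\tfrac12[\psi^\dagger_\downarrow(x),\psi_\downarrow(y)],\quad B'=\tfrac12[\psi^\dagger_\downarrow(y),\psi_\downarrow(x)].$$
The anticommutation relations give
$$\{O^\dagger(x),O(y)\}=W\big(\tfrac12\{\rho_\downarrow(x),\rho_\downarrow(y)\}+AB-AB'\big),$$
$$\tfrac12\{P^\dagger(x),P(y)\}=AB+\tfrac14W^2,\qquad\tfrac12\{S^\dagger(x),S(y)\}=-AB'+\tfrac14W^2 .$$

In the scalar product $\langle\{O_1^\dagger,O_2\}\rangle$, the projection of $O$ on the linear fields is
$$O_{\rm lin}=\langle\rho_\downarrow\rangle\psi_\uparrow+\langle P\rangle\psi^\dagger_\downarrow-\langle S\rangle\psi_\downarrow .$$
Let $r_k=V^{-1/2}w_k\int e^{-ikx}(O-O_{\rm lin})$. Dropping the negative term $-\frac12\iint W^4$, we obtain
$$\sum_k\langle\{r_k^\dagger,r_k\}\rangle\le\sum_{X=\rho_\downarrow,P,S}\ \sum_q\mathcal B(q)\,\tfrac12\langle\{\delta X_q^\dagger,\delta X_q\}\rangle. \tag{A3}$$
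Here $\delta X=X-\langle X\rangle$, Fourier transforms are unitary, and
$$\mathcal B(q)=\frac1V\sum_kw_k^2w_{k+q}^2\le\frac{CN}{1+|q|}+o(N). \tag{A4}$$
The last bound follows from $d^3k=(2\pi/|q|)\,kk'\,dk\,dk'$, with $k'=|k+q|$.

Regard $\delta X(x)$ as a function with values in the Hilbert space defined by the symmetrized expectation. Its squared $L^2$ norm is at most $CN^2V$. By (A2), its piecewise constant average over the small cubes has squared norm at most $C_\epsilon NV$. The remainder has mean zero on each cube. By Poincaré's inequality, at most a fraction $C\epsilon$ of its squared norm lies in $|q|\le\epsilon^{-1/2}$. So (A3) is at most $(C\sqrt\epsilon+o(1))N^3V$.

Now $\rho_\uparrow\rho_\downarrow=\frac12[\psi^\dagger_\uparrow,O]$ and $|\langle[c_{k\uparrow}^\dagger,r_k]\rangle|\le\langle\{r_k^\dagger,r_k\}\rangle^{1/2}$. There are $O(NV)$ interacting modes. Hence
$$g'\!\int\langle\rho_\uparrow\rho_\downarrow\rangle\le g'\!\int\big(\langle\rho_\uparrow\rangle\langle\rho_\downarrow\rangle+|\langle P\rangle|^2-|\langle S\rangle|^2\big)+(C\epsilon^{1/4}+o(1))NV .$$

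Put $\bar\rho=\frac12\langle\rho_\uparrow+\rho_\downarrow\rangle$, $U=g'\bar\rho$ and $\Delta=g'\langle P\rangle+h$. The functions $U$ and $\Delta$ are uniformly bounded. The Gibbs variational principle for the Nambu operator
$$\mathfrak h=\begin{pmatrix}\tilde\xi-wUw&-w\Delta w\\-w\bar\Delta w&-\tilde\xi+wUw\end{pmatrix}$$
gives
$$Vf(H')\ge g'\!\int(|\langle P\rangle|^2+\bar\rho^2)-\operatorname{Tr}G(\mathfrak h^2)-\kappa_1N\sum_x\langle d_x\rangle-(C\epsilon^{1/4}+o(1))NV. \tag{A5}$$

**Stability of the uniform solution.** We need a quantitative counterpart of the minimum property in [7]. Since $G(y)=T\sum_{\omega_n>0}\log(1+y/\omega_n^2)$, it is uniformly concave on bounded intervals. Klein's inequality gives
$$\operatorname{Tr}G(\mathfrak h^2)\le\operatorname{Tr}\big[G(E^2)+G'(E^2)(\mathfrak h^2-E^2)-c(\mathfrak h^2-E^2)^2\big].$$
The contribution linear in $U$ to the middle term is $o(N)V$, since its integrand is odd in $\xi$. The quadratic contribution is $2\sum_q\Pi(q)(|\Delta_q|^2+|U_q|^2)$, where
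$$\Pi(q)=\frac1V\sum_kG'(E_k^2)w_k^2w_{k+q}^2 .$$

For bounded $q$, $\Pi(q)/N$ tends to the angular average of $\Gamma(|q|\cos\vartheta)$, with
$$\Gamma(a)=\int G'(E^2)\,w^2(\xi)\,w^2(\xi+a)\,d\xi .$$
The factor $w^2G'(E^2)=w^2\tanh(E/2T)/4E$ decreases with $|\xi|$ at fixed $w$, and increases strictly with $w^2$. So $\Gamma$ is the convolution of two symmetric decreasing functions. It is nonincreasing in $|a|$, and
$$\Gamma''(0)=-\int(w^2G')'(w^2)'\,d\xi<0 .$$
Together with (A4) for large $q$, this gives $\Pi(0)-\Pi(q)\ge cN\min(1,q^2)-o(N)$, uniformly in $q$.

With $\mathcal G=\sum_q\min(1,q^2)(|\Delta_q|^2+|U_q|^2)$, we arrive at
$$\begin{aligned}-\operatorname{Tr}G(\mathfrak h^2)\ge{}&-2\sum_kG(E_k^2)+2\Pi(0)\int(\Delta_T^2-|\Delta|^2-U^2)\\&+cN\mathcal G+c\operatorname{Tr}(\mathfrak h^2-E^2)^2-o(N)V.\end{aligned} \tag{A6}$$

**Case (ii).** Here $2g'\Pi(0)\le1-c$. Insert (A6) in (A5) and minimize pointwise over $\langle P\rangle$ and $\bar\rho$. The remaining quadratic expression is at least $-2\Pi(0)h^2/(1-2g'\Pi(0))\ge-\chi Nh^2$. Letting $\epsilon\to0$ after $N\to\infty$ proves the claim.

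**Case (i).** The gap equation gives $2g\Pi(0)=1+o(1)$. Thus the first integral in (A5) and the first line of (A6) add up to $Vf_{\rm BCS}+o(N)V$.

The commutators of $w$ or $\tilde\xi$ with $\Delta$ or $U$ have squared Hilbert–Schmidt norm at most $CN\mathcal G$. Up to such terms, the upper left block of $\mathfrak h^2-E^2$ is
$$-2\xi w^2U+w^4(U^2+|\Delta|^2-\Delta_T^2).$$
The cross term in its squared norm is odd in $\xi$. Hence
$$N\int(|\Delta|^2-\Delta_T^2)^2\le C\operatorname{Tr}(\mathfrak h^2-E^2)^2+CN\mathcal G+o(N)V .$$

By (A2) and (5), we may replace each $\Psi_x$ by its mean in $\sum\langle d_x\rangle$, with error $o(V)$. Poincaré's inequality then gives
$$\sum_x\langle d_x\rangle\le C\mathcal G+C\int(|\Delta|^2-\Delta_T^2)^2+o(V).$$
For small $\kappa_1$, independent of $\epsilon$, the second line of (A6) dominates the $\kappa_1$ term in (A5). Letting $\epsilon\to0$ after $N\to\infty$ and using (A1) completes the proof. ∎

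## Appendix B. Zeros of the Partition Function

We prove Lemma 1, working with the finitely many modes that enter $H$. Choose a real one-particle basis and exchange particles and holes of spin down. All operators then conserve the number of the new fermions.

Let $\Gamma(B)$ be the second quantization of a one-particle matrix $B$, and let $\tau_1,\tau_3$ be Pauli matrices in Nambu space. Call $B$ *expansive* if $B^\dagger\tau_1B\ge\tau_1$, and *strictly expansive* if the inequality is strict.

Let $\mathcal C$ consist of zero and of the number-conserving operators $X$ such that $\operatorname{Tr}\Gamma(B)X\ne0$ for every strictly expansive $B$. This class has four properties.

1. *It contains the identity.* A strictly expansive matrix cannot have eigenvalue $-1$, and $\operatorname{Tr}\Gamma(B)=\det(1+B)$.

2. *It is closed under limits.* The operators $\Gamma(B)$ span all number-conserving operators, because the exterior powers are inequivalent irreducible representations. So for $X\ne0$ the trace is a nonzero polynomial in $B$, and Hurwitz's theorem applies.

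3. *It is preserved by left multiplication with $\Gamma(B')$, for invertible expansive $B'$.* This includes $B'=e^A$ whenever $\tau_1A+A^\dagger\tau_1\ge0$. The kinetic generator is a real multiple of $\tilde\xi\tau_3$ and gives zero. The generator of $uP^\dagger+vP$ gives $2\operatorname{diag}(\operatorname{Re}v,\operatorname{Re}u)$ tensored with a positive rank-one operator. It is therefore allowed when $\operatorname{Re}u,\operatorname{Re}v\ge0$.

4. *Its invertible members are preserved by left multiplication with $e^{a\rho_\uparrow\rho_\downarrow(x)}$, for $a>0$.*

To prove property 4, put $\mathsf S=(P+P^\dagger)(x)/2\nu$. Its eigenvalues are $0,\pm1$, and $\rho_\uparrow\rho_\downarrow=\nu^2(2\mathsf S^2-1)$. By property 3,
$$\operatorname{Tr}\Gamma(B)z^{\mathsf S}X=A_+z+A_0+A_-z^{-1}\ne0\qquad(|z|\ge1).$$
Also $A_+\ne0$, since $z^{\mathsf S-1}X$ has a nonzero limit in $\mathcal C$ as $z\to\infty$. The two roots $z_1,z_2$ of $A_+z^2+A_0z+A_-$ thus lie in the open unit disc.

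With $\gamma=e^{-2a\nu^2}$, the trace in question is a nonzero multiple of
$$1+z_1z_2-\gamma(z_1+z_2)=\tfrac{1+\gamma}2(1-z_1)(1-z_2)+\tfrac{1-\gamma}2(1+z_1)(1+z_2).$$
Each ratio $(1+z_i)/(1-z_i)$ has positive real part, so their product is never a negative number. The expression therefore does not vanish. This is the elementary two-spin step behind the Lee–Yang theorem [21].

Trotter's formula now puts $\exp[-\beta H+\int(uP^\dagger+vP)]$ in $\mathcal C$ for $\operatorname{Re}u,\operatorname{Re}v\ge0$. The extra factor in Lemma 1(ii) equals
$$(1-\nu^2u^2)\,z^{\mathsf S},\qquad z=\frac{1+\nu u}{1-\nu u},\qquad|z|>1,$$
so it is covered by property 3, and by property 2 when $\nu u=1$.

Finally take $B=e^{b\tau_1}$ and let $b\downarrow0$. By Hurwitz's theorem, each trace in Lemma 1 vanishes nowhere or everywhere on its domain. It is entire and positive at zero source, so it vanishes nowhere. ∎
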